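# Deterministic local matching in $\log^{3/2}\Delta$ rounds, with a nearly tight lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $\varepsilon$, we compute a $(1-\varepsilon)$-approximate maximum weight matching in any graph deterministically in $O(\log^{3/2}\Delta+\log^*n)$ LOCAL rounds. The previous dependence on the maximum degree $\Delta$ was $\log^2\Delta$, even for constant approximation. We also show that the exponent $3/2$ is optimal: any deterministic constant approximation needs $\Omega(\log^{3/2}\Delta/(\log\log\Delta)^{7/2})$ rounds, even on regular bipartite graphs.

## 1. Introduction

We work in the LOCAL model. Vertices have distinct $O(\log n)$-bit identifiers and know $n$ and a degree bound $\Delta\ge2$. Messages and local computation are unbounded. We write $\mathrm{opt}(G)$ for the maximum weight of a matching, and $\tilde O(x)$ for $x\,\mathrm{polylog}\,x$.

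### Previous results

Even, Medina and Ron [EMR] gave deterministic approximation schemes for matching in this model and in the model of local computation algorithms. The table shows their distributed bound and the best later deterministic bounds known to us.

| Source | Ratio and problem | Rounds |
|---|---|---|
| Even–Medina–Ron [EMR] | $1-\varepsilon$, unweighted | $\Delta^{O(1/\varepsilon)}+O(\varepsilon^{-2}\log^*n)$ |
| Fischer [Fi] | $1/2-\varepsilon$ | $O(\log^2\Delta\log\frac1\varepsilon+\log^*n)$ |
| Harris [Ha] | $1-\varepsilon$, weighted | $\tilde O(\varepsilon^{-4}\log^2\Delta+\varepsilon^{-1}\log^*n)$ |
| Cohen–Roghani [CR], using [AKO] | $1-\varepsilon$, unweighted bipartite | $O(\varepsilon^{-1}(\log^2\frac\Delta\varepsilon+\log^*n))$ |
| Ghaffari–Grunau [GG1] | constant, unweighted | $\tilde O(\log^{4/3}n)$ |

The known lower bounds for constant approximation are $\Omega(\log\Delta/\log\log\Delta)$ [KMW] and $\Omega(\log^*n)$ [CHW, LW].

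### New results

**Theorem 1.** Let $0<\varepsilon\le1/2$. A $(1-\varepsilon)$-approximate maximum weight matching can be computed deterministically in the following numbers of rounds.

- (a) On all graphs with arbitrary positive weights: $O(\varepsilon^{-1}\log^{3/2}\Delta)+\tilde O(\varepsilon^{-3}\log\Delta+\varepsilon^{-4}+\varepsilon^{-1}\log^*n)$.
- (b) In the same setting, for fixed $\varepsilon$: $O(\log^{3/2}\Delta+\log^*n)$.
- (c) On unweighted bipartite graphs: $O(\varepsilon^{-1}(\log^{3/2}\Delta+\log^2\frac1\varepsilon+\log^*n))$.

**Theorem 2.** Fix $\alpha\in(0,1)$. There is $c>0$ such that for every large enough $\Delta$ there is $n_1$, with $\log^*n_1\le\log^*\Delta+O(1)$, for which the following holds. Let $\exp(-\ln^{1/4}\Delta)\le\varepsilon\le1-\alpha$, and let $n\ge n_1$ be even. A deterministic algorithm that finds a $(1-\varepsilon)$-approximate maximum matching in every $\Delta$-regular bipartite $n$-vertex graph needs at least
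$$\frac{c\,\ln^{3/2}\Delta}{\varepsilon\,\ln^{7/2}(\varepsilon^{-1}\ln\Delta)}$$
rounds. This holds even if the identifiers are $1,\dots,n$ and the bipartition is given.

So for every fixed approximation ratio, the best $f$ in a running time $f(\Delta)+O(\log^*n)$ is $\log^{3/2}\Delta$, up to a factor $(\log\log\Delta)^{7/2}$ that we leave open. Randomized algorithms are strictly faster: they need $\tilde O(\log\Delta)$ rounds in general [Ha] and $O(1)$ rounds on regular graphs [KPSW].

**Corollary 3.** The following hold deterministically.

- (a) For fixed $\varepsilon$, there is a stateless local computation algorithm for $(1-\varepsilon)$-approximate maximum weight matching with $2^{\tilde O(\log^2\Delta)}\log^*n$ probes per query.
- (b) A constant-approximate maximum matching can be found in $\tilde O(\log^{6/5}n)$ rounds.
- (c) A maximal matching can be found in $O(\log^{3/2}\Delta\cdot\log n)$ rounds.

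For (a), the bound of [EMR] is exponential in $\Delta^{O(1/\varepsilon)}$, polynomial in $\log^*n$, and depends on the weights. Simulating [Ha] gives the exponent $\tilde O(\log^3\Delta)$. Part (c) improves the $O(\log^2\Delta\log n)$ bound of [Fi]; for large $\Delta$, the $\tilde O(\log^{5/3}n)$ bound of [GG2] remains better.

### Ideas and credits

The rounding method of [HKP, Fi] has $\log\Delta$ steps. Each step pairs edges into paths and cycles and spends $r$ rounds to achieve error $1/r$. The errors add up, which forces $r\approx\log\Delta$. We make the *squares* of the errors add up, so that $r\approx\sqrt{\log\Delta}$ suffices. Tracking accumulated error with a potential is an idea from [Ha].

The lower bound turns an algorithm into a two-player game, in the spirit of Marks [Ma], using a version of the ID graphs of [BCG+]. We then measure the advantage of moving late when a price in the game follows a random walk. This step was inspired by Cleve's coin-flipping bound [Cl].

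Parameter names are local to each section.

## 2. The algorithm

### 2.1 Smooth flows on paths

**Lemma 4.** Let $P$ be a disjoint union of paths and cycles with distinct node identifiers. Each edge $e$ has a reference direction and a real number $g_e$. For any integer $r\ge1$, one can compute in $O(r)$ rounds a flow $\sigma_e\in[-1,1]$ along the reference directions such that:

1. the net outflow at each node of degree two has absolute value at most $1/r$;
2. $\sum_e g_e\sigma_e\ge0$;
3. in each component, at least half of the edges have $|\sigma_e|=1$.

*Proof.* Regard $g_e$ and $\sigma_e$ as changing sign when $e$ is reversed. Consider a component with $m$ edges. If $m\le40r$, send one unit of flow along the whole component, in a direction that satisfies (2).

Otherwise, number the nodes consecutively, unrolling a cycle periodically, and let edge $j$ go from $j-1$ to $j$. The rules below are local and do not depend on the origin or direction of this numbering.

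Let $(Ku)_j=\frac1{2r+1}\sum_{|i|\le r}u_{j+i}$, with zeros beyond the ends of a path. Define heights by $S_j-S_{j-1}=(Kg)_j$, and break ties between heights by identifiers. Put $R=16r$. The *window* of edge $j$ consists of those nodes $j-R,\dots,j+R-1$ that exist. Let $p_j$ be its highest node. Set $s_j=1$ if $p_j\ge j$, and $s_j=-1$ otherwise. Output $\sigma=Ks$.

Property (1) holds because $|\sigma_{j+1}-\sigma_j|\le2/(2r+1)$.

Call $j$ a *sink* if $s_j=1$ and $s_{j+1}=-1$, and a *source* if the signs are reversed. At a sink, $p_j\ge j\ge p_{j+1}$, so both of these nodes lie in both windows. Hence $p_j=p_{j+1}=j$, and $j$ is the highest node within distance $R$. In particular, sinks are more than $R$ apart.

For (2), symmetry of $K$ gives $\langle g,\sigma\rangle=\langle Kg,s\rangle$. If $s_l=1$, then $p_l$ lies in the window of edge $l+1$, so $S_{p_l}\le S_{p_{l+1}}$. A maximal run $s_{i+1}=\dots=s_j=1$ ends at a sink or at an end of the path, so $p_j=j$. Thus $S_i\le S_{p_{i+1}}\le S_{p_j}=S_j$, and the run contributes $S_j-S_i\ge0$. If a whole cycle has $s=1$, it contributes $S_{p_{l+m}}-S_{p_l}\ge0$. The case $s=-1$ is symmetric.

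For (3), there are at most $2m/R+5$ sinks, sources and ends. Each causes $|\sigma_j|<1$ for at most $2r$ edges. The total is at most $m/4+10r\le m/2$. ∎

### 2.2 Sparsification

**Theorem 5.** Let $0<\varepsilon\le1/9$ and $L=\log_2(\Delta/\varepsilon)$. Given weights $w$ and a point $x^0$ in the matching polytope of $G$, one can deterministically find, in $O(L^{3/2}/\varepsilon)$ rounds, a subgraph $H$ of maximum degree $O(L^{3/2}/\varepsilon^2)$ with
$$\mathrm{opt}(H)\ge w\cdot x^0-O(\varepsilon)\,\mathrm{opt}(G).$$

*Proof.* **Cleaning.** Greedy edge coloring gives $w(E)\le2\Delta\,\mathrm{opt}(G)$. Let $w_{\max}(v)$ be the largest weight at $v$. Delete every edge with $x^0_e<\varepsilon/\Delta$, and every edge with $w_e<(\varepsilon/\Delta)w_{\max}(v)$ at an endpoint $v$. The loss in $w\cdot x^0$ is at most
$$\frac\varepsilon\Delta\Big(w(E)+\sum_vw_{\max}(v)\Big)\le6\varepsilon\,\mathrm{opt}(G).$$
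Keep the name $x^0$ for the remaining vector. Set
$$B=2(L+2),\qquad N=\lceil2^{11}L\rceil,\qquad r=\lceil6\sqrt N/\varepsilon\rceil,\qquad \tau=\frac{\varepsilon}{Br}.$$

**Buckets.** Direct each edge toward its larger identifier, and let $\hat w_e$ be $w_e$ rounded up to a power of two. At each vertex, group the edges with $x^0_e<\tau$ into *buckets* by $\hat w_e$ and by direction (in or out). A vertex has at most $B$ buckets.

A bucket $b$ has weight $\hat w_b$, load $\ell_b(x)=\sum_{e\in b}x_e$, and capacity $c_b=\ell_b(x^0)+\varepsilon/B$. Its penalty is $\psi_b(\ell)=0$ for $\ell\le c_b$, and
$$\psi_b(\ell)=\varepsilon^{-1}\big(\ell\ln(\ell/c_b)-\ell+c_b\big)\quad\text{for }\ell>c_b.$$
This function is nondecreasing and continuously differentiable, with $\psi_b''(\ell)=1/(\varepsilon\ell)$ above $c_b$.

**The potential.** Call an edge *active* while $x_e<\tau$. Only active edges will change. Let $\beta_t=\varepsilon\sqrt{\varepsilon/\Delta}\,(1-2^{-10})^{-t}$ and
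$$\Psi_t(x)=\Big(1+\frac{\varepsilon t}N\Big)w\cdot x-\sum_b\hat w_b\psi_b(\ell_b(x))-\beta_t\sum_{e\text{ active}}w_e\sqrt{x_e}.$$
Since $x^0_e\ge\varepsilon/\Delta$, we have $\Psi_0(x^0)\ge(1-\varepsilon)w\cdot x^0$. Also $\beta_N\ge2^{-3L/2}e^{2L}\ge2$.

**Step $t$, for $t=1,\dots,N$.** Let $x$ be the current vector and $A$ its active set. For $e\in A$, let $h_e$ be the power of two in $(x_e/4,x_e/2]$. In each bucket, pair up active edges with equal $h_e$, leaving at most one single edge for each value of $h_e$.

The pairs and singles are the nodes of a graph $P$ with edge set $A$ and maximum degree at most two. Let $F$ be the function $\Psi_t$ with its last sum taken over the fixed set $A$. Apply Lemma 4 to $P$ with the locally computable numbers $g_e=h_e\,\partial_eF(x)$, and set
$$x'_e=x_e+\sigma_eh_e\qquad(e\in A).$$
The $N$ steps take $O(Nr)$ rounds. Edges in buckets always have values in $(0,\frac32\tau)$.

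**Claim:** $\Psi_t(x')\ge\Psi_{t-1}(x)$.

Expand $F$ around $x$. The linear term is $\sum g_e\sigma_e\ge0$. There are two remainders to bound.

*Penalties.* The two edges of a pair both point in or both point out, so $|\sigma_e+\sigma_{e'}|\le1/r$. The singles in a bucket change its load by less than $\tau\le c_b/r$ in total, since their step sizes are distinct powers of two. So, with $\ell=\ell_b(x)$ and $M=\max(\ell,c_b)$, the load changes by at most $2M/r\le M/2$.

If $\ell<c_b/2$, the Taylor remainder of $\psi_b$ is zero. Otherwise $M\le2\ell$ and $\psi_b''\le2/(\varepsilon M)$ on the relevant interval, so the remainder is at most $8\ell/(\varepsilon r^2)$. As $\sum_b\hat w_b\ell_b(x)\le4\,w\cdot x$, these remainders cost at most
$$\frac{32}{\varepsilon r^2}\,w\cdot x\le\frac\varepsilon N\,w\cdot x.$$

*Square roots.* For $|d|\le u/2$,
$$\sqrt{u+d}\le\sqrt u+\frac d{2\sqrt u}-\frac{d^2}{16u^{3/2}}.$$
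So every remainder is favorable, and an edge with $|\sigma_e|=1$ gains at least $\beta_tw_e\sqrt{x_e}/256$. Within a component of $P$, both $\hat w_e$ and $h_e$ are constant, so $w_e\sqrt{x_e}$ varies by a factor less than 3. By Lemma 4(3), the total gain is at least $2^{-10}\beta_tU$, where $U=\sum_{e\in A}w_e\sqrt{x_e}$.

The active set only shrinks. Therefore
$$\Psi_t(x')\ge F(x')\ge F(x)-\frac\varepsilon Nw\cdot x+2^{-10}\beta_tU=\Psi_{t-1}(x),$$
which proves the claim.

**Output.** Let $z$ be the final vector with its active entries set to zero. Put $X=\sum_b\hat w_b(\ell_b(z)-c_b)^+$. We have
$$\psi_b(\ell)\ge\frac{((\ell-c_b)^+)^2}{2\varepsilon\ell}\ge2(\ell-c_b)^+-2\varepsilon\ell.$$
Together with the claim and $\beta_N\ge2$, this gives
$$(1-\varepsilon)w\cdot x^0\le(1+\varepsilon)w\cdot z-\sum_b\hat w_b\psi_b(\ell_b(z))\le(1+9\varepsilon)w\cdot z-2X\le(1+9\varepsilon)(w\cdot z-X).$$

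Each overloaded bucket now deletes a maximal set of edges of total value at most $\ell_b(z)-c_b$. Call the result $z'$ and its support $H$. Then $w\cdot z'\ge w\cdot z-X$.

Each bucket has load at most $c_b+\frac32\tau$, so each vertex has load at most $1+2\varepsilon$. All nonzero entries are at least $\tau$, so $H$ has degree at most $2/\tau=O(L^{3/2}/\varepsilon^2)$.

Finally, consider a set $S$ of $2k+1$ vertices.

- If $k\ge1/\varepsilon$, then $z'(E[S])\le(1+2\varepsilon)(k+\frac12)\le(1+3\varepsilon)k$.
- If $k<1/\varepsilon$, then $z'_e\le x^0_e+\frac32\tau$ and $\tau\le\varepsilon^2/6$ give $z'(E[S])\le k+\frac32\tau k(2k+1)\le(1+3\varepsilon)k$.

By Edmonds' theorem [Ed], these odd-set and vertex constraints place $z'/(1+3\varepsilon)$ in the matching polytope of $H$. Hence $\mathrm{opt}(H)\ge w\cdot z'/(1+3\varepsilon)$. ∎

### 2.3 Proof of Theorem 1

It suffices to achieve ratio $1-O(\varepsilon)$ for $\varepsilon\le1/9$. Besides the bounds in the table, we use two published results.

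- Harris [Ha, Theorem 1.3], with failure probability $\varepsilon$, gives a randomized algorithm $\mathcal R$ that runs in $\tilde O(\varepsilon^{-3}\log\Delta)$ rounds and has expected weight $(1-O(\varepsilon))\mathrm{opt}(G)$. By discarding conflicting edges, we may assume that it always outputs a matching.
- Cohen and Roghani [CR, Corollary 5.2] deterministically compute a $(1-\varepsilon)$-approximate unweighted fractional matching in $O(\varepsilon^{-1}\log\Delta)$ rounds.

(a) Each edge computes, from its neighborhood, the probability $x^0_e$ that $\mathcal R$ selects it. This computation is deterministic, and $x^0$ lies in the matching polytope. Apply Theorem 5 and run Harris's deterministic algorithm on $H$. The logarithm of the degree of $H$ is $O(\log(\varepsilon^{-1}\log\Delta))$, which gives the stated bound.

(b) Sparsify as in (a), obtaining a degree bound $\Delta_1$. While the current bound $\Delta_i$ exceeds a large constant depending on $\varepsilon$, sparsify again with error $\varepsilon/\log\Delta_i$. Then $\Delta_{i+1}\le\sqrt{\Delta_i}$, so the errors sum to $O(\varepsilon)$. These further stages take $\mathrm{poly}\log\log\Delta$ rounds in total.

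The final graph $H$ has constant degree, so $\mathcal R$ takes $t=O(1)$ rounds on it. Color $H^{2t+1}$ with $O(1)$ colors in $O(\log^*n)$ rounds [Li]. Fix the random strings one color class at a time by conditional expectations, as in [GHK]. Vertices of one color influence disjoint sets of edges, so the conditional expected weight never decreases.

(c) Take $x^0$ from [CR]. In a bipartite graph it lies in the matching polytope. Apply Theorem 5, and run the bipartite algorithm from the table on $H$. ∎

### 2.4 Proof of Corollary 3

(a) Simulate Theorem 1(b). One value $x^0_e$ costs $\Delta^{\tilde O(\log\Delta)}$ probes. In the first sparsification, a new value depends only on the $O(r\Delta)$ edges at the vertices along $O(r)$ steps of its path. The recursion therefore costs a factor $(r\Delta)^{O(N)}=2^{O(\log^2\Delta)}$. The later sparsifications have radius $\mathrm{poly}\log\log\Delta$. The last stage needs $O(1)$ color queries in a constant-degree graph, and [EMR] answers each with $O(\log^*n)$ probes to that graph.

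(b) We follow [GG1], which proves the following clustering theorem. Given $a\le\log n$ and vertex values in $[1/n,1]$, one can partition the graph in $\tilde O(a\log n)$ rounds into clusters of diameter $O(a)$, such that vertices whose closed neighborhoods meet at most $d=2^{\tilde O(\log n)/a}$ clusters carry $0.9$ of the total value.

Ignore isolated vertices. The standard doubling procedure [Fi] gives, in $O(\log n)$ rounds, a constant-approximate fractional matching $x$ with all $x_e\ge1/n$. Let $|x|$ be its size. Cluster using the vertex loads as values, and delete the vertices that meet more than $d$ clusters. At least $0.8|x|$ remains.

Assign each remaining edge to the cluster of one endpoint. Let $x_{v,C}$ be the load at $v$ from the edges $E_C$ assigned to $C$. Each cluster picks a maximal multiset of its edges with degrees at most $\lceil dx_{v,C}\rceil$. Every edge of $E_C$ then has a saturated endpoint, so the multiset has size at least $d\,x(E_C)/2$.

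The union has at least $0.4d|x|$ edges and degree at most $2d$. It therefore contains a matching of size at least $0.1|x|$. Apply Theorem 1(b) to its underlying graph, and take $a=\log^{1/5}n$.

(c) Color $G^{2t+1}$ once with $\Delta^{O(1)}$ colors. Each run of Theorem 1(b) then takes $O(\log^{3/2}\Delta)$ rounds. Removing the endpoints of a $\frac12$-approximate matching at least halves the matching number, so $O(\log n)$ runs suffice. ∎

## 3. From algorithms to games

A *game of length $T$* is a finite rooted tree with all leaves at depth $T$. Max makes the odd-numbered moves and Min makes the even-numbered moves. Each leaf $\omega$ carries $p(\omega)\in\mathbb R$ and $x(\omega)\in\{0,1\}$.

A *price process* consists of independent real random variables $Z_1,\dots,Z_{T+1}$ and a price $\xi\in[0,1]$ that is a measurable function of their sum. Both players learn $Z_t$ just before move $t$. Max receives $p(\omega)+\xi x(\omega)$ from Min. The value of the game is defined by backward induction.

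A finite nonempty family of games of length $T$ is *$(\Delta,\varepsilon)$-fair* if, for every price process:

- every game in the family has value in $[-1/\Delta,1/\Delta]$;
- the average value lies in $[(\mathbb E\xi-\varepsilon)/\Delta,\ \mathbb E\xi/\Delta]$.

**Proposition 6.** For every $\Delta\ge2$ there is $n_1$, with $\log^*n_1\le\log^*\Delta+O(1)$, for which the following holds. Let $1\le R\le\Delta$, $\delta\ge1/\Delta$, $\varepsilon>0$ and $\varepsilon+3\delta\le1$. If an $R$-round algorithm solves the problem in Theorem 2 for some even $n\ge n_1$, then there is a $(\Delta,\varepsilon+3\delta)$-fair family of length $2R+4$.

The proof occupies the rest of this section.

### 3.1 An ID graph

**Lemma 7.** There is a simple bipartite graph $I$ with sides $A,B$ of size $m=\Delta^{O(R)}$ and girth greater than $2R+2$, whose edges carry a label in $[\Delta]$ at each end, with the following property. For each $\phi:B\to[\Delta]$, all but at most $\delta m$ vertices $a\in A$ are *$\phi$-good*: for every $i\in[\Delta]$, some edge $ab$ has label $i$ at $a$ and label $\phi(b)$ at $b$.

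*Proof.* Let $d=\lceil32\Delta/\delta\rceil$ and $m=(d\Delta^2)^{2R+3}$. Include each possible labeled edge independently with probability $d/m$.

Fix $A_0\subseteq A$ with $|A_0|\ge\delta m$, and a map $A_0\cup B\to[\Delta]$. The number of edges between $A_0$ and $B$ that agree with the map is binomial with mean at least $32\Delta m$. It is at least $16\Delta m$, except with probability at most $e^{-4\Delta m}$. There are at most $e^{2\Delta m}$ choices of the set and the map.

The expected number of cycles of length at most $2R+2$, including parallel pairs, is at most $\sum_{j\le2R+2}(d\Delta^2)^j\le m$. So some outcome satisfies all the edge counts and has at most $2m$ such cycles. Delete one edge from each cycle. Every choice of $A_0$ and map still has an agreeing edge.

If more than $\delta m$ vertices were not $\phi$-good, extending $\phi$ to them by their missing labels would give a contradiction. ∎

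An *$I$-graph* is a finite nonempty $\Delta$-regular port-numbered multigraph, colored by $V(I)$, in which each edge maps to an edge of $I$ whose labels are its port numbers. Non-backtracking walks map to non-backtracking walks. Hence an $I$-graph is simple and bipartite, and its radius-$R$ balls are trees with distinct colors. Vertices with colors in $A$ are called *left*, and the others *right*.

A *rule* maps each colored radius-$R$ view to a port or to "unmatched". Its matching consists of the edges chosen by both endpoints.

### 3.2 Duality

**Lemma 8.** There is $n_0$, bounded by an exponential tower of constant height in $\Delta$, with the following property. If a rule matches at least a $1-\varepsilon-\delta$ fraction of the vertices in every $I$-graph with at most $n_0$ vertices, then there is a $(\Delta,\varepsilon+3\delta)$-fair family of length $2R+4$.

*Proof.* **Stars.** Implement the rule by a protocol in which both ends of each edge initially know its image in $I$. Left and right vertices speak alternately, left first. They exchange views for $2R$ steps, using a finite alphabet. In two final steps, each vertex sends the bit 1 on its chosen port and 0 on the others. Extend the protocol to arbitrary incoming messages, in any way that sends the final bit 1 on at most one port.

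A *transcript* $\omega$ is an edge of $I$ followed by any $2R$ messages and two bits. Let $x(\omega)$ be the product of the bits. Let $K$ be the number of transcripts.

A *left star* is a $\Delta$-tuple of transcripts that a left vertex following the protocol can see on its ports when its neighbors send arbitrary messages. Its $i$th transcript starts with an edge labeled $i$ at a common vertex $a\in A$. Right stars are defined symmetrically. For a function on transcripts, its value on a star means the sum over that star. Every star $S$ has $x(S)\le1$.

Call a nonnegative weighting $\mu$ of the stars *balanced* if every transcript has the same total weight in left stars as in right stars. Given a nonzero integral balanced $\mu$, create $\mu_S$ vertices for each star $S$, and join left ports bijectively to right ports with the same transcript. This is an $I$-graph. By induction on the steps, the protocol produces exactly the prescribed transcripts on it.

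The balanced weightings form a pointed cone defined by $K$ equations with coefficients in $\{0,\pm1\}$. By Cramer's rule, each extreme ray has an integral generator of total weight at most $n_0:=(K+1)!$. The hypothesis therefore gives
$$\sum_{S\text{ left}}\mu_S\big(x(S)-1+\varepsilon+\delta\big)\ge0$$
on the extreme rays, and hence on the whole cone. Farkas' lemma yields a function $p$ on transcripts with $p(S)+x(S)\ge1-\varepsilon-\delta$ on left stars and $p(S)\le0$ on right stars. Since $x(S)\le1$, for every $\xi\in[0,1]$ we obtain
$$p(S)+\xi x(S)\ge\xi-\varepsilon-\delta\ \ \text{(left)},\qquad p(S)+\xi x(S)\le\xi\ \ \text{(right)}.\tag{1}$$

**The games.** In the game $G_a$, for $a\in A$, Max first picks $i\in[\Delta]$. Min then picks an edge $e$ of $I$ with label $i$ at $a$. They complete the transcript, with Max choosing the left messages and Min the right messages.

Fix a price process. Let $v_e=v_e(Z_1,Z_2)$ be the value just after $e$ is chosen, and let $\bar\xi=\mathbb E[\xi\mid Z_1,Z_2]$. If $e_1,\dots,e_\Delta$ have labels $1,\dots,\Delta$ at a common vertex of $I$, then
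$$\sum_iv_{e_i}\ge\bar\xi-\varepsilon-\delta\ \ \text{(vertex in }A),\qquad\sum_iv_{e_i}\le\bar\xi\ \ \text{(vertex in }B).\tag{2}$$
For the first inequality, play the $\Delta$ games in parallel with the same $Z_t$. Let Min play optimally in each, and let Max follow the protocol. The expected payoff in game $i$ is at most $v_{e_i}$. The resulting leaves form a left star, so (1) applies. The second inequality is symmetric.

Let $u_{a,i}$ be the minimum of $v_e$ over the edges with label $i$ at $a$. Fix $Z_1,Z_2$. By (2), every $b\in B$ has a label $\phi(b)$ such that all edges with this label at $b$ satisfy $v_e\le\bar\xi/\Delta$. By Lemma 7,
$$\max_iu_{a,i}\le\bar\xi/\Delta\quad\text{for all but at most }\delta m\text{ vertices }a.\tag{3}$$

Let $A'$ be the set of good vertices obtained for the constant price $\xi=1$. Then $|A'|\ge(1-\delta)m$. For $a\in A'$, every label occurs at $a$, so $G_a$ is well defined. By monotonicity in the price, $u_{a,i}\le1/\Delta$ for $a\in A'$ under every price process.

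The value of $G_a$ is $\mathbb E\max_i\mathbb E[u_{a,i}\mid Z_1]$. It is at most $1/\Delta$. Averaging over $i$ and using (2) shows that it is at least $(\mathbb E\xi-\varepsilon-\delta)/\Delta$. By (3), its average over $A'$ is at most $(\mathbb E\xi+2\delta)/\Delta$. Subtracting $2\delta/\Delta$ from $p$ makes $(G_a)_{a\in A'}$ the required family. ∎

### 3.3 Identifiers: proof of Proposition 6

Suppose that no such fair family exists. By Lemma 8, every rule has a *bad* $I$-graph: one with at most $n_0$ vertices, of which the rule matches less than a $1-\varepsilon-\delta$ fraction.

Let $q$ be the number of rules, and put $k=2m$ and $N=2kn_0^2q^{n_0^k}$. Split any $kN$ identifiers into $k$ groups of size $N$, one for each color. Choosing one identifier from each group turns the given algorithm into a rule. Some rule arises from at least a $1/q$ fraction of these choices.

We use the box argument of Erdős [Er]. Sample $n_0$ identifiers independently from each group. Applying Jensen's inequality once per group shows that, with probability at least $q^{-n_0^k}$, all choices from the samples give this rule. The probability of a repeated sample is at most $kn_0^2/N<q^{-n_0^k}$. So there are $n_0$ distinct identifiers in each group such that all choices from them give the same rule.

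Assign these identifiers injectively, respecting colors, to a bad $I$-graph for that rule. Each radius-$R$ ball uses each color at most once. Hence the algorithm behaves on this graph exactly as the rule does.

Starting from $\{1,\dots,n\}$, build disjoint bad components in this way while at least $kN+2\Delta$ identifiers are unused. The number left over is even and at least $2\Delta$. Put any $\Delta$-regular bipartite graph on them.

The whole graph has a perfect matching, but the algorithm matches fewer than $(1-\varepsilon-\delta)n+kN+2\Delta$ vertices. This is a contradiction for $n\ge(kN+2\Delta)/\delta$. Uniformly in the allowed $R$ and $\delta$, this threshold is bounded by a tower of constant height in $\Delta$. ∎

## 4. Fair games are long

**Proposition 9.** Fix $\alpha\in(0,1)$. Let $L=\ln\Delta$ be large enough, let $e^{-L^{1/4}}\le\varepsilon\le1-\alpha$, and put $\ell=\ln(L/\varepsilon)$. Every $(\Delta,\varepsilon)$-fair family has length $\Omega_\alpha\big(L^{3/2}/(\varepsilon\ell^{7/2})\big)$.

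Theorem 2 follows from Propositions 6 and 9. Take $\delta=\alpha\varepsilon/3$, so that $\varepsilon\le\varepsilon+3\delta\le\min(2\varepsilon,1-\alpha^2)$. Algorithms with more than $\Delta$ rounds already satisfy the bound.

The proof follows the derivative of the game's value with respect to the price. This derivative is a martingale that starts near $1/\Delta$ and ends in $\{0,1\}$. Fairness will limit how fast it can spread out. Below, $c$ and $C$ denote positive constants that depend at most on $\alpha$ and may change from line to line.

### 4.1 An inequality for one step

Define the even probability densities
$$k(z)=(1+|z|)^{-3},\qquad k_w(z)=k(z/w)/w\quad(w\ge1).$$
One of $|u|$ and $|z-u|$ is at least $|z|/2$, so $k*k\le16k$. Likewise $k_w*k_w\le16k_w$. Direct calculation gives $k_w\ge k/w$ and $|k_w'|\le3wk$.

Let $Q_s$ be the density of a sum of $1+\mathrm{Poisson}(s)$ independent samples from $k$. For $0\le s\le2$,
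$$e^{-2}k\le Q_s\le e^{30}k,\qquad\partial_sQ_s=k*Q_s-Q_s.\tag{4}$$

**Lemma 10.** Let $Q=Q_s$ with $0\le s\le2$, and let $\|\cdot\|$ be the $L^2(Q)$ norm. Let $\rho\ge0$ be bounded, with $\int\rho Q=1$. Put
$$g_w=k_w*\rho,\qquad\zeta_w=\frac{\rho+g_w}{\int(\rho+g_w)Q},\qquad D_w(\rho)=\int\rho\ln(\rho/\zeta_w)\,Q.$$
For every power of two $M\ge2$,
$$\|\sqrt\rho-1\|^2\le C\ln M\Big(M^{-2}+\sum_{w=2,4,\dots,M}D_w(\rho)\Big).$$

*Proof.* Write $\eta=\|\sqrt\rho-1\|\le\sqrt2$, $G_w=\int g_wQ$ and $\psi_w=g_w/G_w$. Each $D_w$ is a relative entropy, so it is nonnegative.

*The smoothed function is nearly constant.* Let $\bar g=g_w/g_w(0)$. Since $\ln k_w$ is $(3/w)$-Lipschitz, $|\sqrt{\bar g(z)}-1|\le C|z|/w$ for $|z|\le w$. This range contributes at most $Cw^{-2}\ln w$ to $\|\sqrt{\bar g}-1\|^2$.

For $|z|>w$ we have $Q\le Cw^{-2}k_w$. Also $\int\bar gk_w\le16$. So this range contributes at most $Cw^{-2}$.

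Normalizing $\sqrt{\bar g}$ at most doubles its distance from the unit vector 1. Hence, for some $K=C\sqrt{\ln M}\ge2$,
$$\|\sqrt{\psi_w}-1\|\le K/w\qquad(2\le w\le M).$$
If $\eta\le2K/M$, we are done. Otherwise take the power of two $w\in[2K/\eta,4K/\eta)$. Then $2\le w\le M$ and $\|\sqrt\rho-\sqrt{\psi_w}\|\ge\eta/2$.

*The smoothed function is not too small.* Let $b=c_0/\eta\le w$, for a small absolute constant $c_0$. We claim that $\int\rho k_w\ge cb/w$. If $b\le1$, this follows from $k_w\ge cQ/w$.

If $b>1$, then $Q\ge cb^{-3}$ on $[0,b]$. So the part of $[0,b]$ where $\rho<1/4$ has length at most $Cb^3\eta^2=Cc_0^2b\le b/2$. As $k_w\ge1/(8w)$ on $[0,b]$, the claim follows.

Since $k_w*Q\ge ck_w$, we obtain $G_w\ge c/(\eta w)\ge c/K$.

*Conclusion.* We have $\zeta_w=(1-\beta)\rho+\beta\psi_w$ with $\beta=G_w/(1+G_w)\ge c/K$. Pointwise,
$$|\sqrt\rho-\sqrt{\zeta_w}|=\frac{\beta|\rho-\psi_w|}{\sqrt\rho+\sqrt{\zeta_w}}\ge\frac\beta2|\sqrt\rho-\sqrt{\psi_w}|.$$
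Relative entropy dominates squared Hellinger distance, so $D_w\ge\|\sqrt\rho-\sqrt{\zeta_w}\|^2\ge c\eta^2/K^2$. ∎

### 4.2 The price process

We now prove Proposition 9. Appending forced moves preserves fairness. So suppose, for a contradiction, that there is a fair family of length
$$T=\lfloor c_1L^{3/2}/(\varepsilon\ell^{7/2})\rfloor,$$
where $c_1$ is a small constant chosen at the end. For large $L$, we have $L\le T\le e^{3\ell/2}$.

For $\theta\in[0,1]$, put $d_t=(-1)^{t+1}\theta/2$ for $1\le t\le T$, and $d_0=d_{T+1}=0$. Let $Z_t$ have density $Q_{s_t}$, where $s_t=1+d_t-d_{t-1}\in[0,2]$. In effect, increasing $\theta$ delays Max's moves and advances Min's.

Write $\lambda_t=\lambda_0+Z_1+\dots+Z_t$. The total increment $S=\lambda_{T+1}-\lambda_0$ is a sum of $T+1+\mathrm{Poisson}(T+1)$ samples from $k$. **Its law does not depend on $\theta$.**

Treating samples of magnitude at most $T$ by their variance, and the others by their mean magnitude, gives $\mathbb E|S|\le C\sqrt{T\ell}$. Choose $\Lambda=C\sqrt{T\ell}\ge1$ so that $\Pr(|S|>\Lambda)\le\alpha/2$. Let $\xi$ be $\lambda_{T+1}/\Lambda$ clipped to $[0,1]$, and multiply all payoffs by $\Lambda$.

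For a node $\tau$ at depth $t$, the backward induction reads
$$V_\tau=Q_{s_{t+1}}*W_\tau.$$
At an internal node, $W_\tau$ is the maximum (for even $t$) or minimum (for odd $t$) of $V_{\tau'}$ over the children $\tau'$. At a leaf,
$$W_\tau(\lambda)=\Lambda p(\tau)+x(\tau)\min(\Lambda,\max(0,\lambda)).$$
By induction, all these functions are bounded, nondecreasing and 1-Lipschitz in $\lambda$, and jointly Lipschitz in $(\lambda,\theta)$. A prime on them denotes $\partial_\lambda$.

Choose independently a uniform root $\tau_0$ from the family, a uniform $\theta\in[0,1]$, and a uniform $\lambda_0\in[-\Lambda,2\Lambda]$. For $1\le t\le T$, let $\tau_t$ be the first optimal child of $\tau_{t-1}$ at $\lambda_t$. Define the *regret function*
$$R_t=(-1)^{t+1}(W_{\tau_{t-1}}-V_{\tau_t})\ge0.$$
It vanishes at $(\lambda_t,\theta)$. There are finitely many nodes, and $(\lambda_t,\theta)$ has a density. By Rademacher's theorem, almost surely all the value functions are differentiable at this point. Hence
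$$\nabla W_{\tau_{t-1}}=\nabla V_{\tau_t}\quad\text{at }(\lambda_t,\theta).\tag{5}$$

Put $Y_t=V'_{\tau_t}(\lambda_t)$ for $t\le T$, and $Y_{T+1}=W'_{\tau_T}(\lambda_{T+1})\in\{0,1\}$. With $f_t(z)=W'_{\tau_t}(\lambda_t+z)$, equation (5) gives
$$Y_t=\int f_tQ_{s_{t+1}},\qquad Y_{t+1}=f_t(Z_{t+1}).$$
Thus $Y$ is a martingale.

Fairness gives $|V_{\tau_0}|\le\Lambda/\Delta$, so $\int W'_{\tau_0}=\int V'_{\tau_0}\le2\Lambda/\Delta$. Therefore, for any probability density $\kappa$,
$$Y_0\le C\Lambda/\Delta,\qquad\mathbb EY_0\le1/\Delta,\qquad\mathbb E(\kappa*V'_{\tau_0})(\lambda_0)\le1/\Delta.\tag{6}$$
Fairness and the choice of $\Lambda$ also give
$$\mathbb EY_0=\frac{\mathbb E[V_{\tau_0}(2\Lambda)-V_{\tau_0}(-\Lambda)]}{3\Lambda}\ge\frac{1-\alpha/2-\varepsilon}{3\Delta}\ge\frac\alpha{6\Delta}.\tag{7}$$

### 4.3 Total regret is small

**Lemma 11.** $\displaystyle\Gamma:=\sum_{t=1}^T\mathbb E(k*R_t)(\lambda_t)\le2\varepsilon\Lambda/\Delta$.

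*Proof.* Let $Jf=k*f-f$, and let a dot denote $\partial_\theta$. By (4), for a node $\tau$ at depth $t$, almost everywhere
$$\dot V_\tau=Q_{s_{t+1}}*\dot W_\tau+(\dot d_{t+1}-\dot d_t)JV_\tau.$$
Since $J$ commutes with convolution,
$$E_t:=\mathbb E\,JV_{\tau_t}(\lambda_t)=\mathbb E\,JW_{\tau_t}(\lambda_{t+1}).$$
As $R_t(\lambda_t)=0$, it follows that $E_{t-1}-E_t=(-1)^{t+1}\mathbb E(k*R_t)(\lambda_t)$.

Now use (5), the fact that $\dot W=0$ at leaves, and summation by parts:
$$\mathbb E\dot V_{\tau_0}(\lambda_0)=\sum_{t=0}^T(\dot d_{t+1}-\dot d_t)E_t=\sum_{t=1}^T\dot d_t(E_{t-1}-E_t)=\frac\Gamma2.$$
The left side is the average value at $\theta=1$ minus the average value at $\theta=0$. These two price processes have the same expected price, so fairness bounds the difference by $\varepsilon\Lambda/\Delta$. ∎

Small regret means that moves barely change smoothed derivatives. Let $\kappa$ be an even Lipschitz probability density with $|\kappa'|\le bk$. Define
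$$G_t=(\kappa*V'_{\tau_t})(\lambda_t),\qquad G^-_{t+1}=(\kappa*f_t)(Z_{t+1}).$$
Given the history through move $t$, the mean of $G^-_{t+1}$ is $G_t$. Integration by parts gives $|G_t-G_t^-|=|(\kappa'*R_t)(\lambda_t)|$. Using $R_t\ge0$ and (6), we obtain
$$\mathbb EG_0\le1/\Delta,\qquad\sum_{t=1}^T\mathbb E|G_t-G_t^-|\le b\Gamma.\tag{8}$$

### 4.4 The martingale spreads slowly

Let $\rho_t=f_t/Y_t$ and $\eta_t^2=\int(\sqrt{\rho_t}-1)^2Q_{s_{t+1}}$. If $Y_t=0$, then $f_t=0$ almost everywhere, and we set $\rho_t=1$.

Consider $\Phi(y,g)=y\ln(1+g/y)$, with $\Phi(0,g)=0$. It satisfies $0\le\Phi\le g$ and is 1-Lipschitz in $g$. For $\kappa=k_w$, direct substitution gives
$$\mathbb E\big[\Phi(Y_t,G_t)-\Phi(Y_{t+1},G^-_{t+1})\big]=\mathbb E[Y_tD_w(\rho_t)].$$
Summing over $t$ and using (8) with $b=3w$ yields
$$\sum_{t=0}^T\mathbb E[Y_tD_w(\rho_t)]\le1/\Delta+3w\Gamma.$$
By Lemmas 10 and 11, for every power of two $M\ge2$,
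$$\Delta\sum_{t=0}^T\mathbb E[Y_t\eta_t^2]\le C\ln M\,\big(T/M^2+\ln M+M\varepsilon\Lambda\big).\tag{9}$$

### 4.5 The martingale must spread

Let $h(u)=u\ln u-u+1$. Telescope $\mathbb E[Y_t\ln Y_t]$, and use $Y_{T+1}\in\{0,1\}$ together with (6) and (7). Since $\ln\Lambda=o(L)$,
$$\sum_{t=0}^T\mathbb E\Big[Y_t\int h(\rho_t)Q_{s_{t+1}}\Big]=-\mathbb E[Y_0\ln Y_0]\ge cL/\Delta.\tag{10}$$
To compare this with (9), we use
$$h(u)\le C\ell(\sqrt u-1)^2+6e^{-4\ell}u^{4/3}.\tag{11}$$
The first term covers $u\le e^{24\ell}$. For larger $u$, use $h(u)\le6u^{7/6}$.

We show that the second term contributes little. First, for every node $\tau$ and almost every $\lambda$,
$$W'_\tau(\lambda)\le C\int_{\lambda-1}^{\lambda+1}W'_\tau.\tag{12}$$
This is immediate at a leaf. At a Max node, let $\tau'$ be optimal at $\lambda$. By (4), $V'_{\tau'}$ varies by at most a constant factor on unit intervals. Hence
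$$W_\tau(\lambda+1)-W_\tau(\lambda)\ge V_{\tau'}(\lambda+1)-V_{\tau'}(\lambda)\ge cV'_{\tau'}(\lambda)=cW'_\tau(\lambda).$$
At a Min node, use $[\lambda-1,\lambda]$ instead. This proves (12).

By (12) and (4), $\rho_t(z)\le C(1+|z|)^3$. Now take $\kappa(z)=\frac12(1+|z|)^{-2}$. It satisfies $|\kappa'|=k$ and $\kappa*Q_s\ge c\kappa$. For this kernel,
$$Y_t\int\rho_t^{4/3}Q_{s_{t+1}}\le C\int f_t\kappa\le CG_t.$$
By (8), $\mathbb EG_t\le1/\Delta+\Gamma\le C\Lambda/\Delta$. So the second term of (11) contributes at most $Ce^{-4\ell}T\Lambda/\Delta\le C/\Delta$ to (10).

Combining (9), (10) and (11) gives
$$L\le C\ell\ln M\,\big(T/M^2+\ln M+M\varepsilon\sqrt{T\ell}\big).$$
Choose $M$ to be the power of two in $[a\ell\sqrt{T/L},\,2a\ell\sqrt{T/L})$, for a large constant $a$. For large $L$ we have $\ln M\le2\ell$, so
$$L\le C\Big(\frac L{a^2}+\ell^3+\frac{a\,\ell^{7/2}\varepsilon T}{\sqrt L}\Big)\le C\Big(\frac L{a^2}+\ell^3+ac_1L\Big).$$
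Here $\ell^3=O(L^{3/4})$, and $C$ does not depend on $a$ or $c_1$. Taking $a$ large, then $c_1$ small, and then $L$ large gives a contradiction. This proves Proposition 9 and Theorem 2. ∎
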